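\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\la{\lambda}
\def\La{\Lambda}
\def\al{\alpha}
\def\eps{\varepsilon}
\def\si{\sigma}
\def\om{\omega}
\def\Om{\Omega}
\def\ka{\kappa}
\def\bc{{\mathbf c}}
\def\bk{{\mathbf k}}
\def\Z{{\mathbb Z}}
\def\B{{\mathbb B}}
\def\Sym{{\mathfrak S}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\res{\operatorname{res}}
\def\pr{\operatorname{pr}}
\def\ch{\operatorname{ch}}
\def\Type{\operatorname{Type}}
\def\str#1{\langle #1\rangle}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\title{Schur--Weyl duality and the Vershik--Kerov theorem in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exponential growth rate of the dimensions, and the limits of the normalized Brauer characters, of the irreducible modular representations of the symmetric groups whose diagrams have a bounded number of rows. The prime and the bound are arbitrary. The answer depends on the frequencies of the rows and, through an explicit algorithm of Robinson--Schensted type, on those differences between rows that stay bounded. It requires no knowledge of decomposition numbers.

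{\bf Key words:} modular representations, Schur--Weyl duality, tilting modules, ergodic method, Martin boundary.
\end{abstract}

\section{Introduction}

Vershik and Kerov~\cite{VK81} showed that a normalized irreducible character of a large symmetric group is asymptotically determined by the relative lengths of the rows and columns of its diagram. If the number of rows is bounded, these lengths also give the growth rate of the dimension. In characteristic~$p$, the simple modules~$D^\la$ are indexed by the $p$-regular diagrams, and finding their dimensions and characters is a long-standing open problem. The answer is known for two rows~\cite{James,Erdmann} and for special families, such as the completely splittable modules~\cite{Kl,Mathieu}; there are also general lower bounds (\cite{KMT} and the appendix to~\cite{CEO}). Already for three rows, as far as we know, not even the growth rate has been found in general. A comparison with characteristic zero is unlikely to give it, since a conjecture of Lusztig and Williamson~\cite{LW} predicts exponentially large decomposition numbers for three rows.

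We solve the asymptotic problem for any bounded number of rows (Theorem~\ref{th:main}). The rows of a growing diagram fall into clusters, inside which the differences stay bounded. An algorithm attaches to each cluster a set of words in the alphabet $\{1,\ldots,p\}$. Both the growth rate and the limiting character are elementary functions of these words and the row frequencies. For instance, if $p=2$ and $\la=(b+2,b+1,b)$ has $n$ cells, then $\dim D^\la=(3/\sqrt[3]2)^{n+o(n)}$, whereas the Specht module has dimension $3^{n+o(n)}$. Diagrams with unboundedly many rows are not treated here.

Our setting is a modular analogue of that of Vershik and Tsilevich~\cite{VT}. The ergodic method~\cite{V74} asks for the asymptotics of skew dimensions. They pass to the general linear side of the Schur--Weyl duality and use the RSK algorithm to reduce this to a question about ordinary dimensions, treating bounded and unbounded differences of rows separately. We also pass to the general linear side and reduce to ordinary dimensions, which we study with tilting modules and an affine crystal algorithm. In characteristic zero, the bounded differences cancel out by a determinant identity. In characteristic~$p$ they survive, and the ordinary dimensions become the main difficulty.

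Several other ingredients come from earlier work. One step of our algorithm is a version of Lusztig's parametrization of cells in affine type~$A$ (see~\cite{Xi,CPY}), expressed through extremal vectors in the sense of~\cite{Kashiwara,BN}. The expectation that cells in characteristic~$p$ have a recursive structure appears in~\cite{Andersen}. We identify the step by means of Scopes moves~\cite{Scopes} and Turner's theorem on Rouquier blocks~\cite{Turner}. The numbers $d_\bk(1)$ in the answer are the Frobenius--Perron dimensions of the simple objects of the higher Verlinde categories~\cite{BEO}, whose relation to symmetric groups is studied in~\cite{Coulembier}. The final passage from dimensions to characters is an instance of the Gibbs conditioning principle~\cite{Csiszar}.

Section~\ref{sec:graph} translates the problem into the language of tilting characters. In Section~\ref{sec:strings}, we construct points at which all these characters are nonnegative. The algorithm is described in Section~\ref{sec:alg}. In Section~\ref{sec:main}, we state the main theorem, prove the remaining lemmas, and combine them. Background on tilting modules can be found in~\cite{Jantzen}, and on graded graphs and central measures in~\cite{Kerov}. The ground field is algebraically closed of characteristic $p>0$.

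\section{The modular branching graph}\label{sec:graph}

Let $\B_N$ be the graded graph whose $n$th level consists of the $p$-regular partitions of~$n$ with at most $N$ rows, the edge multiplicities being the composition multiplicities of restrictions. The number of paths from $\mu\vdash m$ to $\la\vdash n$ is $\dim(\mu,\la)=[D^\la|_{\Sym_m}:D^\mu]$. Let $\varphi^\la$ be the Brauer character of~$D^\la$.

For a product $G$ of general linear groups, let $K(G)$ be its character ring with real coefficients. It has the basis of Weyl characters~$s_\la$ and the basis of characters~$t_\la$ of indecomposable tilting modules. Let $\ell_\la(f)$ be the coefficient of~$t_\la$ in~$f$. We write
$$
f\le g\quad\text{if}\quad \ell_\la(f)\le\ell_\la(g)\ \text{ for all }\la.
$$
Let $\La$ be the ring of symmetric functions, $e_r$ the elementary functions, and $\psi_r$ the power sums. We use the following standard facts (see~\cite{Donkin}, \cite[Chapter~II.E]{Jantzen}, \cite{Erdmann}).
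\begin{itemize}\itemsep=-1mm
\item[(T1)] We have $t_\la=s_\la+$ (terms lower in the dominance order), $t_\la t_\mu\ge t_{\la+\mu}$, and $t_{(1^r)}=e_r$.
\item[(T2)] A tilting module remains tilting on a Levi subgroup. Cut a weight~$\la$ of $\GL_N$ into consecutive pieces $\la^1,\ldots,\la^s$, and the variables into corresponding groups. Then the component of~$t_\la$ of lexicographically highest multidegree is $t_{\la^1}\cdots t_{\la^s}$.
\item[(T3)] For a partition $\la$, the characters $t_\la$ for all $N$ come from one element $t_\la\in\La$, which vanishes in $N$ variables if $\la$ has more than $N$ rows. If $L(\cdot)$ denotes the simple modules of the general linear group, then
$\prod_{i,j}(1+x_iz_j)=\sum_\la t_\la(z)\ch L(\la')(x)$.
\item[(T4)] (Schur--Weyl duality.) For $p$-regular $\la$, the function $t_\la$ is the Frobenius characteristic of the projective cover of~$D^\la$.
\end{itemize}
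By (T4), such a $t_\la$ is a polynomial in the $\psi_r$ with $p\nmid r$, and
\begin{equation}\label{SW}
\dim(\mu,\la)=\ell_\la(t_\mu e_1^{n-m}),\qquad
\sum_{\mu\vdash m}\varphi^\mu(g)\,t_\mu=\psi_{r_1}\psi_{r_2}\cdots,
\end{equation}
where $g\in\Sym_m$ has cycle lengths $r_1,r_2,\ldots$ prime to~$p$.

For $\GL_N$, set $U=e_0+e_1+\ldots+e_N+e_N^{-1}$. For general $G$, let $U=U_G$ be the product of these elements over the factors. Then
\begin{equation}\label{U}
U\ge1,\qquad U^2\ge3,\qquad t_\la\le U^{3\max|\la_i|}.
\end{equation}
Nonintegral exponents of $U$ are rounded down. A point~$\om$ of the complex torus of~$G$ is {\it positive} if $t_\la(\om)\ge0$ for all~$\la$. At such a point, $f\le g$ implies $f(\om)\le g(\om)$. Points for $\GL_N$ are regarded as multisets of size~$N$.

\section{Strings}\label{sec:strings}

Let $K=K(\GL_N)$. The {\it beads} of a dominant weight~$\la$ are the integers $b_i=\la_i+N-i$. We identify $s_\la$ with $u^{b_1}\wedge\ldots\wedge u^{b_N}$ in the $N$th exterior power of $\mathbb R[u^{\pm1}]$. Write $\bar x\in\{0,\ldots,p-1\}$ for the residue of~$x$; the residue classes are called {\it runners}. The {\it content} of~$\la$ is $\bc=(c_0,\ldots,c_{p-1})$, where $c_j$ is the number of beads on runner~$j$. We write $\bc'\unlhd\bc$ if, for every~$h$, the sum of any $h$ entries of~$\bc'$ is at most the sum of the $h$ largest entries of~$\bc$.

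Let $K_\bc$ be the span of the $s_\la$ of content~$\bc$, and $\pr_\bc$ the projection onto it. By the linkage principle, $K_\bc$ is also spanned by the $t_\la$ of content~$\bc$. Let $\ka=\ka_\bc$ be the $p$-core with beads $j+pl$, $0\le l<c_j$; then $t_\ka=s_\ka$. Group the factors of a wedge by runners, replace $u^{j+pl}$ by~$y^l$, and divide by the Vandermonde determinants. This identifies $K_\bc$ with the ring of Laurent polynomials symmetric in each of $p$ alphabets $Y_0,\ldots,Y_{p-1}$, where $|Y_j|=c_j$. We choose the overall sign so that $s_\ka$ corresponds to~$1$.

Suppose that $\bc$ is nondecreasing. Set $c_{-1}=0$ and
$$
m_k=c_{p-k}-c_{p-k-1}\quad(1\le k\le p),\qquad H_\bc=\GL_{m_1}\times\ldots\times\GL_{m_p}.
$$
Thus $\sum km_k=N$. Let $W=(W_1,\ldots,W_p)$ be the variables for~$H_\bc$. The substitution $Y_j=\bigcup_{k\ge p-j}\{(-1)^{k-1}w:w\in W_k\}$ defines a surjection
$$
\res\colon K_\bc\to K(H_\bc).
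$$
Let $S_k=\{e^{\pi ih/p}:h=k-1,k-3,\ldots,1-k\}$. For $W$ with entries outside $(-\infty,0]$, set
$$
\str W=\bigcup_{k=1}^p\ \bigcup_{w\in W_k}w^{1/p}S_k,\qquad |\arg w^{1/p}|<\pi/p.
$$
We call $w^{1/p}S_k$ a {\it string} of length~$k$, and $\str W$ a point of {\it format}~$\bc$. All entries of a string have the same $p$th power $y=(-1)^{k-1}w$.

\begin{lemma}\label{l:eval}
Let $\str W$ have format $\bc$.

{\rm(a)} If $f\in K_{\bc'}$ and $f(\str W)\ne0$, then $\bc'\unlhd\bc$.

{\rm(b)} If $f\in K_\bc$, then $f(\str W)=C(W)\cdot(\res f)(W)$, where $C(W)=s_\ka(\str W)$.

{\rm(c)} $C(W)\ne0$.
\end{lemma}

\begin{proof}
In (a) and (b) we may assume that $W$ is generic, and use the formula $s_\la(z)=\det(z_i^{b_j})/\prod_{i<j}(z_i-z_j)$. In the rows belonging to one string, the column of the bead $j+pl$ is $y^l$ times the column~$(z^j)$. Hence the columns of the beads on any $h$ runners have rank at most $\sum_km_k\min(k,h)=c_{p-1}+\ldots+c_{p-h}$. This proves~(a).

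For a string of length $k$, the matrix $(z^j)_{p-k\le j<p}$ is invertible, and its determinant is a monomial in~$w^{1/p}$. Multiply the rows of the string by the inverse matrix. The new row with label~$j$ has $y^l$ in the column of the bead $j+pl$, and zeros on the runners greater than~$j$. There are $c_j$ rows with label~$j$ in total. So for content~$\bc$ the matrix is block triangular, and its diagonal blocks give the alternants in the~$Y_j$. This proves~(b) and shows that, up to a nonzero constant and a monomial in the $w^{1/p}$,
\begin{equation}\label{C}
C(W)=\prod\frac{(y-y')^{k}}{\prod_{z\in S,\,z'\in S'}(z-z')},
\end{equation}
where the product is over the pairs of strings $S,S'$, of lengths $k\le k'$. Each factor is the product of the differences $z-z''$, where $z\in S$ and $z''$ is a $p$th root of~$y'$ outside~$S'$. Since $|\arg z|<k\pi/p\le k'\pi/p<|\arg z''|$, we obtain~(c).
\end{proof}

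\begin{definition}
{\rm A {\it word} is a sequence $\bk=(k_1,k_2,\ldots)$ of letters from $\{1,\ldots,p\}$, almost all equal to~$1$. Its {\it length} is the position of the last letter other than~$1$ (zero for the trivial word). Let $Z_\bk$ be the multiset of the $|\bk|:=\prod_jk_j$ numbers
$$
\exp\Big(\pi i\sum_jh_jp^{-j}\Big),\qquad h_j\in\{k_j-1,k_j-3,\ldots,1-k_j\}.
$$
Let $\Om_N$ be the set of points of size $N$ that are unions of multisets $aZ_\bk$ with $a>0$.}
\end{definition}

Prefixing a letter $k$ to a word turns $Z_\bk$ into $S_k\cdot Z_\bk^{1/p}$. Hence $\Om_N$ consists of the points $\str W$, of all formats, with $W_k\in\Om_{m_k}$. For $p\nmid r$,
$$
d_\bk(r):=\psi_r(Z_\bk)=\prod_{j\ge1}\frac{\sin(\pi rk_j/p^j)}{\sin(\pi r/p^j)}.
$$
These numbers vanish if $k_1=p$. If $k_1<p$, then $d_\bk(1)>0$.

\begin{lemma}\label{l:pos}
All points of $\Om_N$ are positive.
\end{lemma}

\begin{proof}
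By (T2) and homogeneity, it suffices to consider one multiset~$Z_\bk$. The product of its entries is~$1$, so we need only consider weights~$\la$ with $\la_N\ge1$. We use induction on the length of~$\bk$.

Let $\bk=(p,\bk')$. Then $\prod_{z\in Z_\bk}(1+xz)=\prod_{w\in Z_{\bk'}}(1+x^pw)$. The claim follows from~(T3), since the Frobenius twist of a simple module is simple. In particular, $S_p$ is positive.

Let $k_1<p$. Every tilting character of $\SL_2$ is nonnegative at $e^{\pm i\vartheta}$ for $\vartheta=\pi/p^j$, $j\ge1$. This is clear for highest weights less than $p-1$. For the highest weight $p-1+a+pb$ with $0\le a<p$, Donkin's formula~\cite{Donkin} gives the value
\begin{equation}\label{sl2}
\frac{\sin p\vartheta}{\sin\vartheta}\cdot2\cos a\vartheta\cdot t_b(e^{\pm ip\vartheta}),
\end{equation}
with the middle factor omitted if $a=0$. This is zero for $j=1$, and nonnegative for $j>1$ by induction on~$j$. Now let a product of copies of $\SL_2$ act on the natural module~$V$ of $\GL_N$ as on the outer tensor product of the simple tilting modules of dimensions~$k_j$. The direct summands of~$V^{\otimes n}$ are tilting for this group. By~\eqref{SW}, it follows that $t_\nu(Z_\bk)\ge0$ for all $p$-regular partitions~$\nu$.

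If $N<p$, we are done. Otherwise, let $\ka$ be the core for the format of~$Z_\bk$. It has an empty runner, so $s_\ka$ vanishes at the positive point $\om=S_p\cup\{1,\ldots,1\}$ by Lemma~\ref{l:eval}(a). Hence every $t_\nu$ occurring in $s_\ka t_\la$ vanishes at~$\om$. If $\nu$ had $p$ equal parts, (T2) would give $t_\nu(\om)>0$. So all these $\nu$ are $p$-regular, and $s_\ka(Z_\bk)t_\la(Z_\bk)\ge0$. Taking $\la=(1^N)$ and using Lemma~\ref{l:eval}(c), we get $s_\ka(Z_\bk)>0$, and the lemma follows.
\end{proof}

\section{The stabilization algorithm}\label{sec:alg}

\subsection{Stable weights}

Fix a residue $i$ and read the beads of~$\la$ in decreasing order. Write $+$ for a bead $b\equiv i$ with $b+1$ vacant, and $-$ for a bead $b\equiv i+1$ with $b-1$ vacant. Cancel adjacent pairs $+-$ as long as possible. The crystal operator~$\tilde f_i$ advances by one the bead of the first surviving plus. Two weights are {\it connected} if they are joined by a chain of such steps and their inverses. The {\it move}~$M_i$ advances the beads of all surviving pluses. It is {\it clean} if no minus survives.

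For integers $x,x'$, let $A_{x,x'}$ be the derivation of the exterior power that sends $u^{x+pl}$ to $u^{x'+pl}$ for all~$l$ and kills the other monomials. These operators give an action of the loop algebra of~$\mathfrak{gl}_p$. Multiplication by~$\psi_r$ is $\sum_{j=0}^{p-1}A_{j,j+r}$, and $A_{j,j+pr}$ acts on~$K_\bc$ as multiplication by~$\psi_r(Y_j)$. Put
$$
F_i=A_{i,i+1},\qquad E_i=A_{i+1,i},\qquad R_i=e^{E_i}e^{-F_i}e^{E_i}.
$$
Up to signs, $R_i$ acts as the $p$-periodic transposition $(i,i+1)$, both on bead sets and, by conjugation, on the indices of~$A_{x,x'}$. The latter sign is $+$ if $x\equiv x'$.

The moves and the operators with $x\ne x'$ also make sense on~$\La$. In that case we add to the $N$ beads of a partition the beads at all negative integers.

\begin{lemma}\label{l:crystal}
{\rm(a)} If $\nu=\tilde f_i\la$, then $t_\nu\le Ut_\la$ and $t_\la\le U^2t_\nu$ in $K$.

{\rm(b)} In $K$ and in $\La$, the move $M_i$ is clean at~$\la$ if and only if $\ell_\la\circ F_i=0$. In this case $\ell_{M_i\la}=\pm\,\ell_\la\circ R_i^{-1}$.
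\end{lemma}

\begin{proof}
Confine the beads to a long interval that starts at residue~$i$ and ends at residue~$i+1$. (For~$\La$, all positions below the interval are occupied.) After a shift, the corresponding weights are the partitions in a rectangle, say with $M$ columns. Their span is invariant under $E_i$ and~$F_i$. By~(T3), $\ell_\la(s_\nu)$ is the coefficient of~$s_{\nu'}$ in the character of the $\GL_M$-module~$L(\la')$. So the transposes of $F_i$ and~$E_i$ are induced by the translation functors $\mathsf e$ and~$\mathsf f$ of~$\GL_M$ that remove and add a cell of a fixed residue.

Suppose that $\epsilon$ minuses and $\phi$ pluses survive. The modular branching rules (\cite{BK}, \cite[Sections~5 and~7.5]{CR}) state that $\mathsf eL(\la')=0$ exactly when $\epsilon=0$; that for $\nu=\tilde f_i\la$ the module $L(\nu')$ occurs in $\mathsf fL(\la')$ and $L(\la')$ occurs in $\mathsf eL(\nu')$; and that $\mathsf f^{\phi}L(\la')$ is a sum of $\phi!$ copies of $L((M_i\la)')$. Since $F_it_\la$ and $E_it_\nu$ are block components of $e_1t_\la$ and $e_{N-1}e_N^{-1}t_\nu$, we get~(a). For~(b), note also that the Weyl element of $\SL_2$ acts on a highest vector of weight~$\phi$ as $\pm\mathsf f^\phi/\phi!$.
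\end{proof}

Consider the affine permutation $\tau(x)=x+p(2\bar x-p+1)$ of~$\Z$. The inversions of~$\tau^q$ are the pairs $(x,x')$ with
\begin{equation}\label{inv}
0<x'-x<2pq(\bar x-\bar x').
\end{equation}
Their number modulo shifts by~$p$ is proportional to~$q$. Hence a reduced word for~$\tau$, repeated $q$ times, is a reduced word for~$\tau^q$.

\begin{definition}
{\rm Fix a reduced word for $\tau$, and let $\Phi$ be the corresponding composition of moves~$M_i$. A weight~$\la$ is {\it stable} if all moves made in computing $\Phi\la,\Phi^2\la,\ldots$ are clean.}
\end{definition}

Applying Lemma~\ref{l:crystal}(b) along the reduced word, we obtain the following criterion.
\begin{itemize}
\item[$(*)$] The moves of $\Phi^q$ are all clean at~$\la$ if and only if $\ell_\la\circ A_{x,x'}=0$ for all pairs~\eqref{inv}. In this case $\ell_{\Phi^q\la}=\pm\,\ell_\la\circ\tau^{-q}$, where $\tau$ acts as the product of the~$R_i$.
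\end{itemize}

\begin{lemma}\label{l:ideal}
Let $J_\bc\subset K_\bc$ be spanned by the images of the $A_{x,x'}$ with $\bar x>\bar x'$. The operators with $0<x'-x<2pN$ suffice to span it. If $\bc$ is nondecreasing, then $J_\bc=\ker\res$; otherwise $J_\bc=K_\bc$.
\end{lemma}

\begin{proof}
Let $P_j$ be the monic polynomial with roots~$Y_j$. Up to sign, the operators from runner~$a$ to runner~$b$ are
$$
g\mapsto\sum_{y\in Y_b}y^r\,g(Y_a\cup y,\,Y_b\setminus y)\,\frac{P_a(y)}{P_b'(y)},\qquad r\in\Z,
$$
where the other alphabets are unchanged. The variable~$y$ is a root of the polynomial with roots $Y_a\cup y$, which has degree at most~$N$ and an invertible constant term. So any $N$ consecutive values of~$r$ suffice.

The functions $y^rg$ span the ring $K_\bc[y]/(P_b)$. On this ring, $\sum_{y\in Y_b}f(y)h(y)/P_b'(y)$ is a perfect $K_\bc$-bilinear pairing. Therefore the images span the ideal generated by the coefficients of the remainder of~$P_a$ modulo~$P_b$. If $c_a<c_b$, this is the unit ideal. If $\bc$ is nondecreasing, then $K_\bc/J_\bc$ is the universal ring over which $P_0\mid P_1\mid\ldots\mid P_{p-1}$. It is freely generated by the coefficients of~$P_0$ and of the quotients $P_j/P_{j-1}$, with the constant terms inverted. This is~$K(H_\bc)$.
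\end{proof}

\begin{lemma}\label{l:stable}
{\rm(a)} A weight $\la$ of content $\bc$ is stable if and only if $\bc$ is nondecreasing and $\ell_\la$ factors through~$\res$.

{\rm(b)} The weight $\Phi^q\la$ is stable for every $\la$ and every $q\ge pN^2$.

{\rm(c)} If $\bc$ is nondecreasing and $\la$ is not stable, then $\res t_\la=0$.
\end{lemma}

\begin{proof}
Part (a) follows from $(*)$ and Lemma~\ref{l:ideal}. These also show that $\la$ is stable as soon as the moves of~$\Phi^N$ are clean.

Give runner $j$ the rank~$j$, and exchange the ranks of runners $i$ and $i+1$ at each move~$M_i$. By~\eqref{inv}, runner~$i$ has the greater rank before the move. After each application of~$\Phi$, the ranks return to their initial values. Consider the sum of the ranks of all beads. If $\epsilon$ minuses survive, the move changes $(c_i,c_{i+1})$ to $(c_{i+1}-\epsilon,c_i+\epsilon)$. So the sum is preserved by a clean move and increased by any other. It is less than~$pN$, which gives~(b).

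In case (c), some $\nu=\Phi^q\la$ has a content~$\bc'$ with $\sum jc_j'>\sum jc_j$. Then $\bc'\unlhd\bc$ fails, so $t_\nu$ vanishes at all points of format~$\bc$. By Lemmas~\ref{l:pos} and~\ref{l:crystal}(a), $t_\la(\str W)=0$ whenever $W$ has positive real entries. Lemma~\ref{l:eval} now gives $\res t_\la=0$.
\end{proof}

\subsection{Tilting characters of stable weights}

We now work in $\La$, where the numbers~$c_j$ describing a core may be negative. The span of the $s_\nu$ with a given $p$-core $\ka=\ka_\bc$ is a free module, with generator~$s_\ka$, over the ring of symmetric functions in infinite alphabets $Y_0,\ldots,Y_{p-1}$. Here $\psi_r(Y_j)$ acts as $A_{j,j+pr}$. By the Murnaghan--Nakayama rule, $s_\nu=\pm\prod_js_{\nu^j}(Y_j)\cdot s_\ka$, where $(\nu^0,\ldots,\nu^{p-1})$ is the $p$-quotient of~$\nu$. Square brackets denote plethystic substitution, and $Y_{-1}=0$.

\begin{lemma}\label{l:rock}
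If $c_j-c_{j-1}\ge\sum_i|\nu^i|$ for $1\le j<p$, then
$$
t_\nu=\pm\prod_{j=0}^{p-1}t_{\nu^j}[Y_j-Y_{j-1}]\cdot s_\ka.
$$
\end{lemma}

\begin{proof}
The partition $\nu$ lies in a Rouquier block, where it is $p$-regular exactly when $\nu^0=\emptyset$. In that case the lemma is Turner's theorem \cite[Theorem~132, Corollary~134]{Turner}. It expresses the decomposition matrix of the block as a product of two matrices. The first is the Littlewood--Richardson matrix of~\cite{CT,LM}, whose columns are the expansions of $\pm\prod_{j\ge1}s_{\nu^j}[Y_j-Y_{j-1}]\cdot s_\ka$. The second is made of tensor products of decomposition matrices of Schur algebras; by~(T3), it replaces each $s_{\nu^j}$ with~$t_{\nu^j}$.

In general, let $\eta$ have core~$\ka$ and quotient $(\emptyset,\nu^1,\ldots,\nu^{p-1})$. Regard the $Y_j-Y_{j-1}$ as independent alphabets. A partition in the block of~$\eta$ with nonempty zeroth component has more rows than~$\eta$. By~(T1), $\ell_\eta$ therefore factors through the substitution $Y_0=0$. Hence $\ell_\eta=\pm\,\ell_\emptyset\otimes\ell_{\nu^1}\otimes\ldots\otimes\ell_{\nu^{p-1}}$.

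We have $\nu'=\eta'+p(\nu^0)'$ with $\eta'$ restricted. Identify functionals with symmetric functions by the Hall inner product. Steinberg's tensor product theorem and~(T3) give $\ell_\nu=\pm\,\ell_\eta\cdot\ell_{\nu^0}[\psi_p]$. The adjoint of multiplication by~$\psi_{pr}$ is $\sum_jr\,\partial/\partial\psi_r(Y_j)$, which in the new alphabets is $r\,\partial/\partial\psi_r(Y_0)$. So $\ell_\nu=\pm\bigotimes_j\ell_{\nu^j}$, and it remains to pass to dual bases.
\end{proof}

\begin{proposition}\label{p:step}
For nondecreasing $\bc$, there is a bijection $\la\mapsto\mu(\la)=(\mu^1,\ldots,\mu^p)$ from the stable weights of content~$\bc$ to the dominant weights of~$H_\bc$ such that $\res t_\la=t_{\mu(\la)}$. Thus
\begin{equation}\label{step}
t_\la(\str W)=C(W)\,t_{\mu^1}(W_1)\cdots t_{\mu^p}(W_p).
\end{equation}
If $\la$ is a partition, then $\mu^k=\nu^{p-k}$, where $\nu=\Phi^q\la$ is computed with all negative beads added and $q$ is large. Adding $p$ to all parts of~$\la$ adds $k$ to all parts of~$\mu^k$.
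\end{proposition}

\begin{proof}
By Lemma~\ref{l:stable}, the elements $\res t_\la$ for stable partitions~$\la$ form a basis of the polynomial part of~$K(H_\bc)$, with coordinate functionals~$\ell_\la$.

Fix such a $\la$. The specialization $\La\to K$ commutes with $A_{x,x'}$ for $x<x'$. Indeed, its kernel is spanned by the bead sets with a vacant negative position, and a bead moving upwards can fill such a position only by vacating a lower one. So $(*)$ applies to~$\la$ in~$\La$ as well, and $\ell_\la\circ\tau^{-q}=\pm\,\ell_\nu$ with $\nu=\Phi^q\la$.

The operator $\tau^q$ commutes with the $A_{j,j+pr}$. It sends $s_\ka$ to $\pm s_{\tilde\ka}$, where the core~$\tilde\ka$ has $\tilde c_j=c_j+q(2j-p+1)$. In particular, the size of the quotient is preserved, and Lemma~\ref{l:rock} applies to~$\nu$ for large~$q$. Hence $\ell_\la$ is, up to sign, the coefficient of $\prod_jt_{\nu^j}[Y_j-Y_{j-1}]$ in the basis of such products.

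Under $\res$, the alphabet $Y_{p-k}-Y_{p-k-1}$ becomes $W_k$ with its variables multiplied by $(-1)^{k-1}$. So our basis agrees up to signs with the basis of polynomial tilting characters of~$H_\bc$. The signs are~$+$ by Lemmas~\ref{l:eval} and~\ref{l:pos}. Finally, shifting the beads by~$p$ preserves stability and multiplies $t_\la(\str W)$ by $\prod_k(\det W_k)^k$. This extends the result to all weights.
\end{proof}

\subsection{The type of a weight}

\begin{definition}\label{d:type}
{\rm The {\it type} of a dominant weight $\si$ of $\GL_N$ is a set of words defined recursively. For $N=1$, it consists of the trivial word. For $N\ge2$, take a stable weight~$\la$ connected with~$\si$, for example $\Phi^{pN^2}\si$. Compute $\mu(\la)$, and set
$$
\Type(\si)=\{(k,\bk):\ m_k>0,\ \bk\in\Type(\mu^k)\}.
$$}
\end{definition}

The computation involves only moves of beads.

\begin{lemma}\label{l:type}
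The recursion terminates. Its result is independent of the choices made, is the same for connected weights, and is unchanged when a constant is added to all parts of~$\si$. We have $\sum_{\bk\in\Type(\si)}|\bk|=N$, and $t_\si>0$ at every point $\bigcup_{\bk\in\Type(\si)}a_\bk Z_\bk$ with $a_\bk>0$. For $N\ge2$, the type contains a nontrivial word.
\end{lemma}

\begin{proof}
Call $\{\om\in\Om_N:t_\si(\om)>0\}$ the {\it support} of~$\si$. It does not change when a constant is added. By Lemma~\ref{l:crystal}(a), connected weights have the same support. By Lemma~\ref{l:eval} and~\eqref{step}, the content~$\bc$ of~$\la$ is the least format of a point of the support. Moreover, a point $\str W$ of this format with $W_k\in\Om_{m_k}$ lies in the support exactly when each~$W_k$ lies in the support of~$\mu^k$. So the support of~$\si$ determines the numbers~$m_k$ and the supports of the~$\mu^k$.

A step decreases the rank, and produces a letter other than~$1$, unless $m_1=N$. Suppose that $N\ge2$ and $m_1=N$ at every step. By the previous paragraph, $t_\si$ then vanishes at $(e^{\pi i/p^j},e^{-\pi i/p^j},1,\ldots,1)$ for all~$j$. This is impossible, because $t_\si(1,\ldots,1)>0$. Hence the recursion terminates, and the other assertions follow by induction.
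\end{proof}

\smallskip\noindent{\bf Examples.}
By~\eqref{sl2}, the type of $(s,0)$ consists of one word, whose only letter other than~$1$ is $k_r=2$, where $p^{r-1}\le s+1<p^r$.

Let $p=2$ and $\si=(2,1,0)$. After a shift, the beads are $5,3,1$. This weight is stable, with $\mu^1=(0,0,0)$. The zero weight has full support, so the next step uses the least format $(1,2)$, for which $m_1=m_2=1$. Thus $\Type(\si)$ consists of the trivial word and $(1,2,1,\ldots)$.

\section{Asymptotics of dimensions and characters}\label{sec:main}

A sequence of dominant weights $\la(n)$, $n\to\infty$, is called {\it admissible} if the {\it frequencies} $\nu_i=\lim\la_i(n)/n$ exist and each difference $\la_i(n)-\la_{i+1}(n)$ is eventually constant or tends to infinity. The infinite differences cut $\la(n)$ into {\it clusters}. Each cluster has a frequency~$\nu$ and a shape~$\si$, which is a fixed weight up to adding a constant.

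A {\it component} $b$ of the sequence is a cluster together with a word $\bk_b\in\Type(\si)$. Put
$$
\al_b=|\bk_b|\,\nu,\qquad Z_b=Z_{\bk_b},\qquad d_b(r)=d_{\bk_b}(r).
$$
Every sequence of partitions $\la(n)\vdash n$ with at most $N$ rows has an admissible subsequence, so the following theorem describes all possible limits.

\begin{theorem}\label{th:main}
Let $\la(n)\vdash n$ be an admissible sequence of $p$-regular partitions with at most $N$ rows, and let $b$ run over its components of positive frequency. Then $\sum_b\al_b=1$, all $d_b(1)$ are positive, and
\begin{equation}\label{dim}
\lim_{n\to\infty}\frac1n\log\dim D^{\la(n)}=\sum_b\al_b\log\frac{d_b(1)}{\al_b}.
\end{equation}
For every fixed permutation $g$ with cycle lengths $r_1,r_2,\ldots$ prime to~$p$,
\begin{equation}\label{char}
\lim_{n\to\infty}\frac{\varphi^{\la(n)}(g)}{\dim D^{\la(n)}}=\prod_i\ \sum_b\Big(\frac{\al_b}{d_b(1)}\Big)^{r_i}d_b(r_i).
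\end{equation}
\end{theorem}

The main point is the lower bound in~\eqref{dim}. We prove it in Section~\ref{s:lower} by induction along the algorithm, using the lemmas of Section~\ref{s:lemmas}. For this purpose we allow weights of any product~$G$ of general linear groups, with clusters taken in each factor, and we let $n$ run through any real sequence tending to infinity. For positive numbers $a=(a_b)$, let $\om(a)$ be the point of the torus of~$G$ formed by the multisets~$a_bZ_b$.

\subsection{Lemmas on one step of the algorithm}\label{s:lemmas}

Put $\la^\sharp=\Phi^{pN^3}\la$. By Lemma~\ref{l:crystal}(a), there is $L_0=L_0(N,p)$ such that
\begin{equation}\label{sharp}
t_\la\le U^{L_0}t_{\la^\sharp},\qquad t_{\la^\sharp}\le U^{L_0}t_\la.
\end{equation}

\begin{lemma}\label{l:cluster}
Let $\la(n)$ be an admissible sequence for $\GL_N$, constant modulo~$p$. Then the content of $\la(n)^\sharp$ is eventually constant, and the sequence $\mu(\la(n)^\sharp)$ is admissible. Its components correspond to those of~$\la(n)$: a component with word $(k,\bk)$ and parameter~$\al$ gives a component of the factor $\GL_{m_k}$ with word~$\bk$ and parameter~$\al/p$.
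\end{lemma}

\begin{proof}
For large $n$, the clusters stay apart during all the moves. Regard the beads of each cluster as a weight of a smaller group. By the cancellation rule, $M_i$ acts on each cluster as a power of~$\tilde f_i$. It acts on a cluster as~$M_i$ whenever $M_i$ is clean at each lower cluster. So, by Lemma~\ref{l:stable}(b), the lowest cluster becomes stable after $pN^2$ applications of~$\Phi$, the next one after $pN^2$ more, and so on.

Thus $\la(n)^\sharp$ consists of stable clusters~$\si_s$, connected with the original ones. Each is a fixed weight shifted by $pl_s(n)$, where $pl_s(n)/n$ tends to the frequency~$\nu_s$ of the cluster. Their contents add up to the content of~$\la(n)^\sharp$, and so do the numbers~$m_k$.

Distribute the strings of $\str W$ among the clusters accordingly. In~\eqref{step} for $\la(n)^\sharp$, take the component of lexicographically highest multidegree. Up to a fixed monomial, the left side gives the product of the expressions~\eqref{step} for the~$\si_s$, by~(T2). On the right, \eqref{C} shows that $C$ gives the product of the functions~$C$ of the clusters, up to a constant and a fixed monomial. Applying~(T2) to the~$t_{\mu^k}$, we conclude that $\mu^k$ is the concatenation of the weights $\mu^k(\si_s)$, each shifted by a constant independent of~$n$.

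By Proposition~\ref{p:step}, $\mu^k(\si_s)$ is a fixed weight shifted by $kl_s(n)$. So these pieces are exactly the clusters of~$\mu^k$, and their frequencies are $k\nu_s/p$. It remains to apply Definition~\ref{d:type} and Lemma~\ref{l:type}.
\end{proof}

Let $G=\GL_N\times G'$, fix a nondecreasing~$\bc$, and set $H=H_\bc\times G'$. Extend our constructions so that they do nothing to the factor~$G'$, and define
$$
\theta\colon K(G)\to K(H),\qquad\theta(X)=\res\pr_\bc(Xs_\ka).
$$
By Lemma~\ref{l:stable}(c) and Proposition~\ref{p:step}, $\theta$ preserves the order, and
\begin{equation}\label{theta}
\ell_{\mu(\la)}(\theta(X))=\ell_\la(Xs_\ka)\quad\text{for stable $\la$ of content $\bc$}.
\end{equation}

\begin{lemma}\label{l:theta}
There is a constant $L$ such that the following holds for all $X,X'\ge0$.

{\rm(a)} $\theta(XX')\ge\theta(X)\theta(X')$.

{\rm(b)} $U_H\le\theta(U_G^L)$.

{\rm(c)} $X(\str W)\le\big(U_H^L\,\theta(U_G^LX)\big)(W)$ for every point~$W$ of~$H$ whose factors lie in the sets~$\Om_m$.
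\end{lemma}

\begin{proof}
(a) On $K_\bc$, the operator $f\mapsto\pr_\bc(Xf)$ is a content-preserving polynomial in the~$A_{x,x'}$. By the Poincar\'e--Birkhoff--Witt theorem, we may order its monomials so that the factors with $\bar x>\bar x'$ are on the left. A monomial containing such a factor takes values in~$J_\bc$. Any other monomial contains only factors with $\bar x=\bar x'$, so it is a multiplication operator of the ring~$K_\bc$. Hence
$$
\res\pr_\bc(Xf)=\theta(X)\res f.
$$
Apply this to $f=\pr_\bc(X's_\ka)\le X's_\ka$.

(b) Consider the span of the $t_\la$ that occur in $U^js_\ka$ for some~$j$. It is invariant under multiplication by~$K$ and under all the projections. Hence it is invariant under the $A_{x,x'}$ with $\bar x\ne\bar x'$, which are the components of the operators~$\psi_r$ with $p\nmid r$. Their commutators, together with the~$\psi_{pr}$, give all the operators $A_{j,j+pr}$. So the span contains~$K_\bc$. Now (b) follows from~\eqref{theta} and~\eqref{U}.

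(c) Put $\om=\str W$. Suppose that $t_\nu$ occurs in $Xs_\ka$ and $t_\nu(\om)>0$, and let $\bc'$ be the content of~$\nu^\sharp$. By~\eqref{sharp}, $t_{\nu^\sharp}(\om)>0$, so $\bc'\unlhd\bc$. On the other hand, $t_{\nu^\sharp}$ is nonzero at some positive point of format~$\bc'$, and it occurs in $U^{L_0}Xs_\ka$. So $s_\ka$ is nonzero at that point, and $\bc\unlhd\bc'$. Both contents are nondecreasing, so $\bc'=\bc$. Summing~\eqref{sharp} over such~$\nu$ gives
$$
X(\om)s_\ka(\om)\le U_G(\om)^{L_0}\,\big(\pr_\bc(U_G^{L_0}Xs_\ka)\big)(\om).
$$
Divide by $s_\ka(\om)=C(W)>0$ and use Lemma~\ref{l:eval}(b). It remains to bound $U_G(\om)$ by a fixed power of $U_H(W)$. All the terms of~$U_H$ are nonnegative at~$W$, and $U_H(W)\ge3$. Cauchy's bound for the roots of a polynomial gives $|w|\le U_H(W)$ for each entry~$w$. The inverse determinants are also at most $U_H(W)$. So all $|w|^{\pm1}$ are bounded by a fixed power of $U_H(W)$, as required.
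\end{proof}

\subsection{A lower bound for multiplicities}\label{s:lower}

\begin{proposition}\label{p:lower}
Let $\la(n)$ be an admissible sequence for~$G$, let $X$ be the character of a tilting module, and let $I$ be a real number such that
$$
X(\om(a))\ge e^I\prod_ba_b^{\al_b}\quad\text{for all }a.
$$
Then for every $\eps>0$ and all large~$n$ there is an integer~$j$, $0\le j\le n$, with
$$
e^{nI}\,t_{\la(n)}\le X^jU^{\eps n}.
$$
\end{proposition}

\begin{proof}
We use induction on the total length of the words~$\bk_b$.

{\it Induction base.} Suppose that all words are trivial. By Lemma~\ref{l:type}, all differences tend to infinity. The points $\om(a)$ fill the positive real torus, and $(\al_b)$ is the frequency vector~$\nu$. Put
$$
h(\xi)=\inf_a\big(\log X(a)-(\xi,\log a)\big),
$$
so that $h(\nu)\ge I$. By the Gibbs variational principle, $h(\xi)$ is the largest entropy of a probability distribution on a weight basis of~$X$ with mean weight~$\xi$. So $h$ is invariant under the Weyl group and strictly concave where it is finite.

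The optimal distribution for $\nu$ is invariant under the stabilizer of~$\nu$. Approximating it by a rational invariant distribution, we find a rational dominant~$\xi$, arbitrarily close to~$\nu$ and with the same stabilizer, such that $h(\xi)\ge I-\eps$. Choose $q$ so that $\mu=q\xi$ is a weight of~$X^q$.

The multiplicity of the weight $v\mu$ in~$X^{vq}$ is $e^{vqh(\xi)+o(v)}$ as $v\to\infty$. Indeed, the upper bound follows from the definition of~$h$. The growth rate exists by supermultiplicativity, and Stirling's formula bounds it from below by $q$ times the entropy of any rational distribution with mean~$\xi$. For a dominant weight~$\eta$ strictly above~$\mu$, the multiplicity of~$v\eta$ is at most $e^{vqh(\eta/q)}$. Here $h(\eta/q)<h(\xi)$, since $\xi$ is a nontrivial convex combination of Weyl conjugates of~$\eta/q$.

Take $v=p^r$ and $s=qp^r$. Let $Q_r$ be the Frobenius contraction of~$X^s$, in which the multiplicity of a weight~$\eta$ is that of $p^r\eta$ in~$X^s$. The weights of~$Q_r$ lie in a finite set independent of~$r$. By~(T1), $\ell_\mu(Q_r)$ is the multiplicity of~$\mu$ plus a fixed linear combination of the multiplicities of higher dominant weights. So we can fix $r$ such that
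$$
M:=\ell_\mu(Q_r)\ge e^{s(I-2\eps)}.
$$

Let $\rho=(N-1,\ldots,1,0)$ in each factor, and let ${\rm St}=s_{(p^r-1)\rho}$. The weights $(p^r-1)\rho+p^r\eta$ form a union of blocks, with tilting characters ${\rm St}\cdot t_\eta(z^{p^r})$ (see \cite[II.10.5, II.E.9]{Jantzen}). By Weyl's character formula, the projection of ${\rm St}\cdot f(z^{p^r})X^s$ to these blocks is ${\rm St}\cdot(fQ_r)(z^{p^r})$. In particular $Q_r\ge0$, and by iteration
$$
{\rm St}\cdot X^{sj}\ge M^j\,t_{(p^r-1)\rho+sj\xi}.
$$

Take $j=\lfloor(1-\eps)n/s\rfloor$. If $\xi$ was chosen close enough to~$\nu$, then $\la(n)-(p^r-1)\rho-sj\xi$ has size $O(\eps n)$ and is dominant for large~$n$. For a pair of equal frequencies, dominance holds because the entries of~$\xi$ are equal and the difference in~$\la(n)$ tends to infinity. By~(T1) and~\eqref{U}, $e^{nI}t_{\la(n)}\le X^{sj}U^{O(\eps n)}$, with an implied constant independent of~$\eps$. This proves the base.

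{\it Induction step.} Write $G=\GL_N\times G'$, where the first factor has a component with a nontrivial word. After splitting the sequence into finitely many subsequences, we can apply Lemma~\ref{l:cluster} to this factor. We obtain an admissible sequence $\mu(n)$ for~$H$ with a smaller total length of words. Let $W$ be its point with parameters~$a_b^p$ for the components coming from the first factor, and $a_b$ for the others. Then $\str W=\om(a)$, and the monomial $\prod a_b^{\al_b}$ is the same for both sequences.

Fix a large integer $s$ and put $X'=U_H^L\,\theta(U_G^LX^s)$. By Lemma~\ref{l:theta}(c), $X'(W)\ge e^{sI}\prod a_b^{s\al_b}$. Apply the induction hypothesis to~$X'$ and to the sequence $\mu(n)$ indexed by~$n/s$. Together with Lemma~\ref{l:theta}(a,b), it gives $j\le n/s$ such that
$$
e^{nI}t_{\mu(n)}\le(X')^jU_H^{n/s}\le\theta\big(X^{sj}U_G^{L(L+2)n/s}\big).
$$
By~\eqref{theta} and~\eqref{sharp},
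$$
e^{nI}t_{\la(n)}\le X^{sj}\,U_G^{L(L+2)n/s+L_0}\,s_\ka.
$$
Since $L$ does not depend on~$s$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Let $N_0$ be the number of rows of positive frequency. Write $\la=\la(n)$, and let $\la^+$ be the weight of $\GL_{N_0}$ formed by these rows. The equality $\sum\al_b=1$ follows from Lemma~\ref{l:type}. The same lemma and~(T2), applied to the decomposition into clusters, give
\begin{equation}\label{value}
t_{\la^+}(\om(a))\ge e^{o(n)}\prod_ba_b^{n\al_b}\quad\text{for each fixed }a.
\end{equation}
Suppose that some word began with the letter~$p$. By~(T4), we could delete its multiset from~$\om(a)$ without changing the left side, which would then vanish by~(T3). This contradicts~\eqref{value}, so all $d_b(1)$ are positive. Let $h$ be the right side of~\eqref{dim}, and let $\om=\om(a)$ with $a_b=\al_b/d_b(1)$. Thus $e_1(\om)=1$.

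\smallskip
{\it The upper bound.} Let $\om_\delta\in\Om_N$ be obtained from~$\om$ by adding $N-N_0$ entries equal to $\delta>0$. By~(T2) and~\eqref{value},
\begin{equation}\label{value2}
t_\la(\om_\delta)\ge e^{-nh+o(n)}.
\end{equation}
By~\eqref{SW}, $\dim D^\la\cdot t_\la(\om_\delta)\le e_1(\om_\delta)^n\le e^{N\delta n}$. Letting $\delta\to0$, we obtain the upper bound in~\eqref{dim}.

\smallskip
{\it The lower bound.} For every product $e_\gamma$ of elementary functions of total degree~$n$,
\begin{equation}\label{young}
\ell_\la(e_\gamma)\le\dim D^\la.
\end{equation}
Indeed, by~(T3) the left side is the dimension of the $\gamma$-weight space of~$L(\la')$. This is the multiplicity of the Young module~$Y^{\la'}$ in the permutation module~$M^\gamma$ (see~\cite{Donkin}). The former is the projective cover of $D^\la\otimes\operatorname{sgn}$ and the latter is cyclic, whence~\eqref{young}.

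Take small $0<\eps<\delta$, and subtract $\lfloor\delta n\rfloor$ from all parts of~$\la^+$. Index the resulting sequence~$\bar\la$ by $n'=(1-N_0\delta)n$. It has the same words as~$\la^+$, and its parameters~$\al_b'$ are positive with sum~$1$. By the inequality between the arithmetic and geometric means,
$$
e_1(\om(a))=\sum_bd_b(1)a_b\ge e^{h'}\prod_ba_b^{\al_b'},\qquad h'=\sum_b\al_b'\log\frac{d_b(1)}{\al_b'}.
$$
Proposition~\ref{p:lower} gives $e^{n'h'}t_{\bar\la}\le e_1^jU^l$ with $l=\lfloor\eps n'\rfloor$. Multiply by~$e_{N_0}^l$. The right side becomes a sum of $(N_0+2)^l$ products of elementary functions. So one of them contains~$t_\eta$, where $\eta=\bar\la+(l^{N_0})$, with multiplicity at least $e^{n'h'}(N_0+2)^{-l}$. By~(T3), the multiplicity is the same in~$\La$.

For large $n$, the difference $\la-\eta$ is a partition, because $\eps<\delta$ and $\la_{N_0+1}=o(n)$. Hence $t_\la\le t_\eta\,e_{(\la-\eta)'}$, and~\eqref{young} gives
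$$
\dim D^\la\ge e^{n'h'}(N_0+2)^{-l}.
$$
Letting $\eps,\delta\to0$ completes the proof of~\eqref{dim}.

\smallskip
{\it From ordinary dimensions to skew ones.} Fix $m$, and let $q=\lfloor n/m\rfloor$. Consider random vertices $\mu_1,\ldots,\mu_q$ of level~$m$ and $\eta$ of level~$n$ in~$\B_N$, with joint distribution
$$
\prod_{i=1}^q\dim D^{\mu_i}\cdot\ell_\eta\big(t_{\mu_1}\cdots t_{\mu_q}e_1^{n-mq}\big)\,\frac{t_\eta(\om_\delta)}{e_1(\om_\delta)^n}.
$$
Summing over $\eta$ shows that the $\mu_i$ are independent, with distribution
$$
\pi_\delta(\mu)=\dim D^\mu\,t_\mu(\om_\delta)/e_1(\om_\delta)^m.
$$
By~\eqref{SW}, conditionally on $\eta=\la$, each~$\mu_i$ has the distribution
$$
\pi^\la(\mu)=\dim D^\mu\,\dim(\mu,\la)/\dim D^\la.
$$
By~\eqref{dim} and~\eqref{value2}, the event $\eta=\la$ has probability at least $e^{-N\delta n+o(n)}$.

Fix $\mu$ and $\eps>0$. By Hoeffding's inequality, the proportion of indices with $\mu_i=\mu$ differs from $\pi_\delta(\mu)$ by more than~$\eps$ with probability at most $2e^{-2\eps^2q}$. If $N\delta<\eps^2/m$, this probability tends to zero even conditionally on $\eta=\la$. The conditional mean of the proportion is $\pi^\la(\mu)$, so $\limsup_n|\pi^\la(\mu)-\pi_\delta(\mu)|\le\eps$. Letting $\delta\to0$ and then $\eps\to0$, we obtain
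\begin{equation}\label{martin}
\lim_{n\to\infty}\frac{\dim(\mu,\la(n))}{\dim D^{\la(n)}}=t_\mu(\om).
\end{equation}
For $g\in\Sym_m$, we have $\varphi^\la(g)=\sum_\mu\dim(\mu,\la)\varphi^\mu(g)$. By~\eqref{martin} and~\eqref{SW}, the normalized character tends to $\prod_i\psi_{r_i}(\om)$, which is~\eqref{char}. \qed

\begin{corollary}
The Martin boundary of $\B_N$ coincides with its minimal boundary: every limit of the ratios $\dim(\mu,\la)/\dim D^\la$ as $|\la|\to\infty$ defines an ergodic central measure.
\end{corollary}

\begin{proof}
By~\eqref{martin}, each limit is a homomorphism of the ring spanned by the $t_\mu$ with $p$-regular~$\mu$. This ring has nonnegative structure constants, so the Vershik--Kerov ring theorem (see~\cite{Kerov}) applies.
\end{proof}

\smallskip\noindent{\bf Remarks.}
The growth rate of the Specht module $S^{\la(n)}$ is given by~\eqref{dim} with $|\bk_b|$ in place of~$d_b(1)$, and $d_\bk(1)<|\bk|$ for every nontrivial word. So $D^{\la(n)}$ has the same growth rate as $S^{\la(n)}$ if and only if all differences between rows of positive frequency tend to infinity.

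For two rows with a fixed difference~$s$, the first example of Section~\ref{sec:alg} recovers the known asymptotics $(2\cos(\pi/p^r))^{n+o(n)}$, where $p^{r-1}\le s+1<p^r$ (cf.~\cite{Erdmann}). In the second example, the pairs $(\al_b,d_b(1))$ are $(\frac13,1)$ and $(\frac23,\sqrt2)$, which gives the rate $3/\sqrt[3]2$ stated in the introduction.

\begin{thebibliography}{99}

\bibitem{Andersen}H.~H.~Andersen, Cells in affine Weyl groups and tilting modules, {\it Adv. Stud. Pure Math.} {\bf40} (2004).

\bibitem{BN}J.~Beck and H.~Nakajima, Crystal bases and two-sided cells of quantum affine algebras, {\it Duke Math. J.} {\bf123} (2004).

\bibitem{BEO}D.~Benson, P.~Etingof, and V.~Ostrik, New incompressible symmetric tensor categories in positive characteristic, {\it Duke Math. J.} {\bf172} (2023).

\bibitem{BK}J.~Brundan and A.~Kleshchev, On translation functors for general linear and symmetric groups, {\it Proc. London Math. Soc.} {\bf80} (2000).

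\bibitem{CPY}M.~Chmutov, P.~Pylyavskyy, and E.~Yudovina, Matrix-ball construction of affine Robinson--Schensted correspondence, {\it Selecta Math.} {\bf24} (2018).

\bibitem{CR}J.~Chuang and R.~Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, {\it Ann. of Math.} {\bf167} (2008).

\bibitem{CT}J.~Chuang and K.~M.~Tan, Filtrations in Rouquier blocks of symmetric groups and Schur algebras, {\it Proc. London Math. Soc.} {\bf86} (2003).

\bibitem{Coulembier}K.~Coulembier, Inductive systems of the symmetric group, polynomial functors and tensor categories, {\tt arXiv:2406.00892}.

\bibitem{CEO}K.~Coulembier, P.~Etingof, and V.~Ostrik, On Frobenius exact symmetric tensor categories (with an appendix by A.~Kleshchev), {\it Ann. of Math.} {\bf197} (2023).

\bibitem{Csiszar}I.~Csisz\'ar, Sanov property, generalized $I$-projection and a conditional limit theorem, {\it Ann. Probab.} {\bf12} (1984).

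\bibitem{Donkin}S.~Donkin, On tilting modules for algebraic groups, {\it Math. Z.} {\bf212} (1993).

\bibitem{Erdmann}K.~Erdmann, Tensor products and dimensions of simple modules for symmetric groups, {\it Manuscripta Math.} {\bf88} (1995).

\bibitem{James}G.~D.~James, {\it The Representation Theory of the Symmetric Groups}, Lecture Notes in Math. {\bf682}, Springer, 1978.

\bibitem{Jantzen}J.~C.~Jantzen, {\it Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{Kashiwara}M.~Kashiwara, Crystal bases of modified quantized enveloping algebra, {\it Duke Math. J.} {\bf73} (1994).

\bibitem{Kerov}S.~V.~Kerov, {\it Asymptotic Representation Theory of the Symmetric Group and its Applications in Analysis}, Amer. Math. Soc., 2003.

\bibitem{Kl}A.~Kleshchev, Completely splittable representations of symmetric groups, {\it J. Algebra} {\bf181} (1996).

\bibitem{KMT}A.~Kleshchev, L.~Morotti, and P.~H.~Tiep, Lower bounds for dimensions of irreducible representations of symmetric groups, {\it Proc. Amer. Math. Soc.} {\bf148} (2020).

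\bibitem{LM}B.~Leclerc and H.~Miyachi, Some closed formulas for canonical bases of Fock spaces, {\it Represent. Theory} {\bf6} (2002).

\bibitem{LW}G.~Lusztig and G.~Williamson, Billiards and tilting characters for $\SL_3$, {\it SIGMA} {\bf14} (2018).

\bibitem{Mathieu}O.~Mathieu, On the dimension of some modular irreducible representations of the symmetric group, {\it Lett. Math. Phys.} {\bf38} (1996).

\bibitem{Scopes}J.~Scopes, Cartan matrices and Morita equivalence for blocks of the symmetric groups, {\it J. Algebra} {\bf142} (1991).

\bibitem{Turner}W.~Turner, Rock blocks, {\it Mem. Amer. Math. Soc.} {\bf202} (2009), {\tt arXiv:0710.5462}.

\bibitem{V74}A.~M.~Vershik, Description of invariant measures for the actions of some infinite-dimensional groups, {\it Sov. Math. Dokl.} {\bf15} (1974).

\bibitem{VK81}A.~M.~Vershik and S.~V.~Kerov, Asymptotic theory of characters of the symmetric group, {\it Funct. Anal. Appl.} {\bf15} (1981).

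\bibitem{VT}A.~M.~Vershik and N.~V.~Tsilevich, The Schur--Weyl graph and Thoma's theorem, {\it Funct. Anal. Appl.} {\bf55} (2021).

\bibitem{Xi}N.~Xi, The based ring of two-sided cells of affine Weyl groups of type $\widetilde A_{n-1}$, {\it Mem. Amer. Math. Soc.} {\bf157} (2002).

\end{thebibliography}
\end{document}
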